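# Critical Prewetting of a Directed Interface in a Random Medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\ge0$ be a nearest-neighbour path with Gibbs weight $\exp\{\sum_t\omega_{t,X_t}-\lambda\sum_tX_t\}$, where the $\omega_{t,x}$ are i.i.d. Without disorder, the height and the correlation length of $X$ diverge as $\lambda^{-1/3}$ and $\lambda^{-2/3}$ when $\lambda\to0$. Lipowsky and Fisher predicted in 1986 that disorder changes these scales to $\lambda^{-1/2}$ and $\lambda^{-3/4}$. We prove this prediction, up to multiplicative constants, for the log-gamma environment with any parameter, and for every environment that satisfies the usual one-point KPZ estimates. The rescaled height has tails with exponent $2$, in place of the exponent $3/2$ of the pure model, and correlations decay exponentially on the scale $\lambda^{-3/4}$. Given convergence to the Airy sheet, the mean height has an exact asymptotic form with a universal amplitude.

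## 1 Introduction

We study an interface in a two-dimensional random medium, pressed against a hard wall by a weak field. We first define the model and then describe its physical origin.

Let $\mathbb L=\{(t,x)\in\mathbb Z^2:t+x\text{ even}\}$. A *path* is a sequence $(X_t)$ with $(t,X_t)\in\mathbb L$ and $|X_{t+1}-X_t|=1$. The *environment* $(\omega_v)_{v\in\mathbb L}$ is i.i.d. with law $\mathbb P$, and $\mathbb E e^{c|\omega_v|}<\infty$ for some $c>0$. For a path on $[s,t]$ put $\omega(X)=\sum_{r=s+1}^t\omega_{r,X_r}$. For $\lambda>0$, a non-negative path with $X_s=a$ and $X_t=b$ has probability

$$
P^{a,b}_{[s,t]}(X)=\big(Z^{a,b}_{[s,t]}\big)^{-1}\exp\Big\{\omega(X)-\lambda\sum_{r=s+1}^tX_r\Big\}.\tag{1.1}
$$

We omit $a,b$ when both vanish; $s$ and $t$ are then even.

Our assumptions involve only the model without wall and field. Let $G(p,q)=\log\sum_Xe^{\omega(X)}$, the sum being over all paths from $p$ to $q$. Let $g(v)$ be the limit of $n^{-1}G(0,(n,x))$ as $n\to\infty$ and $x/n\to v$. Adding a constant to $\omega$ does not affect (1.1), so we normalize $g(0)=0$.

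**(H1)** For $|v|\le1/2$ one has $-Cv^2\le g(v)\le-cv^2$. For $(n,x)\in\mathbb L$ with $n\ge1$, $|x|\le n/2$, and for $u\ge0$,
$$
\mathbb P\big(|G(0,(n,x))-ng(x/n)|\ge u\big)\le C\exp\{-c\min(u^{3/2}n^{-1/2},u)\}.
$$

**(H2)** For $y\ge1$, $\ \liminf_n\mathbb P\big(G(0,(n,0))\ge yn^{1/3}\big)\ge e^{-Cy^{3/2}}$, along even $n$.

A third assumption is used only for the amplitude in Theorem 1.2.

**(H3)** There are $\chi,\nu>0$ such that $(\chi n^{1/3})^{-1}G\big((0,\nu xn^{2/3}),(n,\nu yn^{2/3})\big)$, with points rounded to $\mathbb L$, converges in law, uniformly on compact sets, to the Airy sheet $\mathcal S(x,y)$ of [DOV].

In the *log-gamma environment*, $e^{-\omega_v}$ has, before normalization, the Gamma law with parameter $\theta>0$. For every $\theta$, (H1) and (H2) are theorems. The function $g$ is computed in [Se]. The two tail bounds in (H1) are the moderate deviation estimates of [BSSh]; bounded $n$ is covered by the exponential moment. Assumption (H2) follows from the Tracy–Widom limit [BCR, KQ, BCD]. Assumption (H3) follows from the convergence to the directed landscape proved in the preprint [Zh]. For general non-degenerate laws the three assumptions are expected but not known.

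The measure (1.1) is the standard effective model of critical prewetting, or complete wetting, in a planar medium with random bonds [HH, LF]. The region under $X$ is a film of unstable phase, and $\lambda$ measures the distance from coexistence.

For $\omega\equiv0$ and general step distributions, Hryniv and Velenik [HV] found the height $H$ of the film by a balance argument. The field energy of an $H^2\times H$ box must match the cost, of order one, of confining the walk to that box. They turned this into estimates by cutting paths into blocks of length $H^2$, comparing partition functions block by block, and coupling two independent copies. The pure problem is now well understood; see [ISV] for the scaling limit, [IOSV] for the Ising model and [GW] for infinitely many lines.

In a random medium the natural box is $H^{3/2}\times H$, and confinement to it costs $H^{1/2}$. The balance becomes

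$$
\lambda H\cdot H^{3/2}\asymp H^{1/2}.\tag{1.2}
$$

This gives the height $\lambda^{-1/2}$ and the correlation length $\lambda^{-3/4}$ predicted by Lipowsky and Fisher [LF] and studied numerically in [HFL]. We know of no earlier proof. The closest rigorous work is that of Basu, Ganguly and Hammond [BGH]. They found the same two exponents, up to subpolynomial factors, for the roughness and the facets of an area-constrained geodesic in Poissonian last passage percolation. That model has zero temperature and no wall. The cost of confining a geodesic to a strip is studied in [DJP, BB].

We follow the strategy of [HV] on the scale (1.2). The main obstacle is that the energy of a block now diverges as $\lambda\to0$. The field is therefore not a bounded perturbation on a block, and two copies need not meet there with positive probability. We show that a positive fraction of the blocks act as funnels, in which the copies are forced to meet. At zero temperature, disjoint paths are usually controlled by the BK inequality, as in [BHS]. We use instead a fractional moment inequality, Lemma 4.1, in the spirit of the convex comparisons of Kahane [Ka] and Junk [Ju]. The chaining in Appendix A is a version of arguments in [BSS, DOV].

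### 1.1 Main results

The weights in (1.1) satisfy $W(X\vee X')W(X\wedge X')=W(X)W(X')$. By Holley's inequality, $P^{a,b}_{[s,t]}$ is stochastically increasing in $a$ and $b$. Hence $P_{[s,t]}$ increases with the interval. Section 2.2 shows that for small $\lambda$ it converges, for almost every $\omega$, to a measure $\mu=\mu^\omega_\lambda$ on bi-infinite paths. The conditional laws of $\mu$ on finite intervals are given by (1.1).

We write $\mathbf P=\mathbb E\mu$ for the averaged law, and $\mathbf E$, $\mathbf{Cov}$ for the corresponding expectation and covariance. This law is invariant under even time shifts. The excess free energy

$$
f(\lambda)=-\lim_{N\to\infty}N^{-1}\mathbb E\log Z_{[0,N]}\ \ge0
$$

exists by superadditivity.

Assumptions (H1) and (H2) are in force from now on, and $\lambda$ is always small enough. The letters $c,C$ denote positive constants that depend only on the law of $\omega_v$.

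The first result describes the height at a point.

**Theorem 1.1.** *There is $T_0$ such that for all $T\ge T_0$,*
$$
\mathbf P\big(X_0>T\lambda^{-1/2}\big)\le C\exp\big\{-c\min(T^2,\,T^{3/2}\lambda^{-1/16})\big\}.
$$
*Moreover, $\mathbf P(X_0>T\lambda^{-1/2})\ge e^{-CT^2}$ for $T\ge T_0$ and $\lambda\le\lambda_0(T)$.*

The second gives the thickness of the film.

**Theorem 1.2.** *One has*
$$
c\lambda^{-1/2}\le\mathbf EX_0\le C\lambda^{-1/2},\qquad c\lambda^{1/2}\le f(\lambda)\le C\lambda^{1/2}.
$$
*There is a constant $\kappa\in(0,\infty)$, the same for all environments, such that under (H3), as $\lambda\to0$,*
$$
f(\lambda)\sim\kappa\sqrt{\chi\nu\lambda},\qquad\mathbf EX_0\sim\frac\kappa2\sqrt{\frac{\chi\nu}\lambda}.
$$

The constant $\kappa$ is characterized by (3.3), in terms of Airy sheets. We do not compute it.

The last two results identify the horizontal scale.

**Theorem 1.3.** *For all even $t\ge0$,*
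$$
|\mathbf{Cov}(X_0,X_t)|\le C\lambda^{-1}\exp\{-c\lambda^{3/4}t\}.
$$
*If $t\le c\lambda^{-3/4}$, then also $\mathbf{Cov}(X_0,X_t)\ge c\lambda^{-1}$.*

**Theorem 1.4.** *Let $\|\cdot\|_I$ be the total variation distance between the laws of $(X_t)_{t\in I}$. For all even $N$,*
$$
\mathbb E\,\big\|P_{[-N,N]}-\mu\big\|_{[-N/2,N/2]}\le C\exp\{-c\lambda^{3/4}N\}.
$$

**Remark 1.5.** The log-gamma disorder becomes arbitrarily weak as $\theta\to\infty$. Thus arbitrarily weak disorder replaces the exponents $1/3$, $2/3$, $3/2$ of [HV] by $1/2$, $3/4$, $2$.

## 2 Proof of Theorem 1.1

### 2.1 Basic bounds on partition functions

Let $\Theta$ be an even integer nearest to $(\chi/(\nu\lambda))^{1/4}$, with $\chi=\nu=1$ if (H3) is not assumed. The vertical and horizontal scales are

$$
H=\Theta^2,\qquad\ell=\Theta^3.
$$

Then $\lambda H\ell\asymp\Theta$, which is (1.2).

*Slab $i$* is the time interval $[i\ell,(i+1)\ell]$, together with the weights at times $i\ell<t\le(i+1)\ell$. A pair $p=(s,x)$, $q=(t,y)$ in $\mathbb L$ is *admissible* if $n=t-s\ge1$ and $|y-x|\le n$. Put $\rho(n)=n^{1/4}\ell^{1/12}$, so that $\rho(\ell)=\Theta$. Since $\rho(1)\gg\log\ell$, summing over polynomially many points will cost nothing.

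**Lemma 2.1.** *There are $c_0,C_0>0$ with the following property. Let $\Xi_i\ge1$ be the smallest number such that, for all admissible pairs in slab $i$,*

$$
-C_0\frac{(y-x)^2}n-\Delta\le G(p,q)\le-c_0\frac{(y-x)^2}n+\Delta,\qquad\Delta=\Big(\Xi_i+\sqrt{\tfrac{\min(|x|,|y|)}H}\Big)\rho(n).\tag{2.1}
$$

*Then $\mathbb P(\Xi_i>D)\le C\exp\{-c\min(D^{3/2},D\Theta^{1/4})\}$ for $D\ge1$.*

The proof is in Appendix A. The $\Xi_i$ are i.i.d., and integrating the tail bound gives

$$
\mathbb Ee^{u\Xi_i}\le e^{Cu^3}\qquad(1\le u\le c\Theta^{1/4}).\tag{2.2}
$$

We write $\Sigma_{i,j}=\Xi_i+\dots+\Xi_{j-1}$, and fix a constant $A_1\ge4\mathbb E\Xi_0$ independent of $\lambda$.

**Lemma 2.2.** *There is $A_0\ge1$ with the following property. Let $p,q$ be admissible in slab $i$, let $D\ge\Xi_i+\sqrt{\max(|x|,|y|)/H}$, and put $w(n)=\sqrt{Dn\rho(n)}$. At least half of $e^{G(p,q)}$ comes from paths that stay within $d=A_0(|y-x|+w(n))$ of the height $x$. The same holds with $y$ in place of $x$.*

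**Proof.** There are at most $2n^2$ intermediate points at distance more than $d$ from that height. By (2.1), the paths through one of them weigh at most $\exp\{-c_0d^2/n+2D\rho(n)\}$. The total weight is at least $\exp\{-C_0(y-x)^2/n-D\rho(n)\}$. Take $A_0$ large. ∎

From here until the appendices, heights denoted by lower-case letters are measured in units of $H$. Put $\mathbb X=(2/H)\mathbb Z_+$ and $x_m=X_{m\ell}/H$. For $x,y\in\mathbb X$ define

$$
Z_{i,j}(x,y)=Z^{xH,yH}_{[i\ell,j\ell]},\qquad K_i(x,y)=\Theta^{-1}\log Z_{i,i+1}(x,y),\qquad\alpha(x,y)=(x-y)^2+x+y.
$$

**Lemma 2.3.** *One has $K_i(x,y)\le C\Xi_i-c\,\alpha(x,y)$. If $|x-y|\le\Theta$, then $K_i(x,y)\ge-C\big(\Xi_i+\alpha(x,y)\big)$.*

**Proof.** Cut a path at a lowest point, of height $z\le\min(x,y)$. The field costs at least $c\Theta z$, so (2.1) gives
$$
K_i(x,y)\le1+\max_z\big\{2\Xi_i+2\sqrt z-cz-c_0(x-z)^2-c_0(y-z)^2\big\}.
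$$
This is at most $C\Xi_i-c\alpha(x,y)$. The lower bound is proved in Appendix B. ∎

The *action* of a non-negative path on $[i\ell,j\ell]$ is $\mathcal A=\sum_{m=i}^{j-1}\alpha(x_m,x_{m+1})$. Note that $\mathcal A\ge\sum_{m=i}^jx_m$.

**Corollary 2.4.** *There are $c_1,C_1>0$ such that the following hold, with $n=j-i\ge1$.*

*(a) The total weight of the non-negative paths on $[i\ell,j\ell]$ with arbitrary endpoints and $\mathcal A\ge A$ is at most $\exp\{\Theta(C_1\Sigma_{i,j}-c_1A)\}$.*

*(b) If $1\le M\le\Theta$ and $x,y\in\mathbb X\cap[0,M]$, then*
$$
Z_{i,j}(x,y)\ge\exp\big\{-C_1\Theta\big(\Sigma_{i,j}+M^2/n+M^{3/2}\big)\big\}.
$$

**Proof.** For (a), use half of the term $-c\alpha$ in Lemma 2.3 to sum over $x_i,\dots,x_j$. This costs a factor $(CH)^{n+1}\le e^{\Theta n}$, and $n\le\Sigma_{i,j}$.

For (b), it suffices to find a sequence in $\mathbb X\cap[0,M]$ from $x$ to $y$ with action at most $C(n+M^2/n+M^{3/2})$. If $n\le2\lceil\sqrt M\rceil$, interpolate linearly and round. Otherwise descend linearly to $0$ in $\lceil\sqrt M\rceil$ steps, stay there, and climb to $y$ in the same way. ∎

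### 2.2 The upper bound

We work under $P_{[-N,N]}$, with $N$ a multiple of $\ell$. Let $T_*=\min(T,\Theta^{1/2})$ and $M=\delta T_*$, where $\delta\le1/2$ is a small constant. We take $T_0$ large depending on $\delta$.

On the event $x_0>T$, let $i<0<j$ be the indices nearest to $0$ with $x_i,x_j\le M$, and put $n=j-i$. The action on $[i\ell,j\ell]$ is at least $M(n-1)$, and by Cauchy–Schwarz it is at least $T^2/(4n)$. If $-r$ is the last negative index with $x_{-r}\le T/2$, the action is also at least $rT/2+T^2/(4r)\ge cT^{3/2}$. Hence

$$
\mathcal A\ge c\big(Mn+T^2/n+T^{3/2}\big).
$$

Condition on $x_i,x_j$ and divide the bound in Corollary 2.4(a) by that in (b). For small $\delta$, the terms $M^2/n+M^{3/2}$ are absorbed. So the probability of this excursion is at most $\min(1,e^{\Theta\zeta})$, where

$$
\zeta=2C_1\Sigma_{i,j}-c\big(Mn+T^{3/2}\big).
$$

For $0\le u\le\Theta$ we have $\min(1,e^{\Theta\zeta})\le e^{u\zeta}$. Take $u=\delta'\sqrt{T_*}$ with $\delta'$ small depending on $\delta$. By (2.2),

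$$
\mathbb Ee^{u\zeta}\le\exp\big\{Cu^3n-cu(Mn+T^{3/2})\big\}\le\exp\big\{-n-c\sqrt{T_*}\,T^{3/2}\big\}.
$$

Summing over $i,j$ gives the upper bound of Theorem 1.1, uniformly in $N$. By monotonicity, $\mu$ exists and satisfies the same bound. ∎

The same comparison controls the area.

**Lemma 2.5.** *There is $C_2$ such that $\mathbf P\big(\sum_{m=0}^nx_m>C_2n\big)\le Ce^{-n}$ for $n\ge1$.*

**Proof.** Work under $P_{[-N,N]}$ and fix a constant $M\ge1$. Let $i\le0$ be the last and $j\ge n$ the first index with height at most $M$. On the event in question, $\mathcal A\ge C_2n+M(j-i-n-2)$. The argument above, with $u=1$, bounds its averaged probability by
$$
\sum_{i\le0,\ j\ge n}\exp\big\{C(j-i)+CM^2-c_1C_2n-c_1M(j-i-n-2)\big\}.
$$
Choose $M$ large and then $C_2$ large, and let $N\to\infty$. ∎

### 2.3 The lower bound

We place a favourable corridor at height $3T$. Let $n=\lceil\sqrt T\rceil$ and let $z\in\mathbb X$ be nearest to $3T$. We choose a small constant $\varepsilon$, then a large constant $A$, then $T$ large, and finally $\lambda$ small depending on $T$.

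For $n\le m<2n$, consider the paths that cross slab $m$ from $z$ to $z$ and stay in $(2T,4T)$. Let $B_m$ be the event that their total weight, without the field, is at least $e^{AT\Theta}$. If $\Xi_m\le\varepsilon T^2$, then by Lemma 2.2 they carry at least half of the weight of all paths from $z$ to $z$. Thus (H2) and Lemma 2.1 give

$$
\mathbb P(B_m)\ge e^{-C(AT)^{3/2}}-Ce^{-c\varepsilon^{3/2}T^3}.
$$

Let $\Xi'_m$ be the value of $\Xi_m$ after the weights above height $2T$ have been resampled independently. It is independent of $B_m$. Consider the event that

- for $n\le m<2n$, the event $B_m$ occurs, $\Xi'_m\le A_1$ and $\Xi_m\le\varepsilon T^2$;
- for $0\le m<n$ and $2n\le m<3n$, one has $\Xi_m\le A_1$.

The slabs are independent, so this event has probability at least $e^{-C_AT^2}$. We work on it.

For $x,y\le T$ and $0\le m<3n$ we claim that $K_m(x,y)\le C$. In the outer slabs this is Lemma 2.3. In the middle slabs, Lemma 2.3 in the resampled environment bounds the paths that do not exceed $2T$. By (2.1), the other paths weigh at most $\exp\{\Theta(2\varepsilon T^2+2\sqrt T+1-c_0T^2)\}\le1$. This proves the claim.

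Fix $x_0,x_{3n}\le T$. The paths with $x_m\le T$ for all $0\le m\le3n$ then weigh at most $e^{Cn\Theta}$. The paths that use the corridor give, by Corollary 2.4(b) on the outer slabs,

$$
Z_{0,3n}(x_0,x_{3n})\ge\exp\big\{\Theta\big(nT(A-C)-CT^{3/2}\big)\big\}.
$$

Here $C$ does not depend on $A$. For large $A$ we conclude that $\mu(\max_{0\le m\le3n}x_m>T)\ge1/2$. By stationarity, $(3n+1)\mathbf P(x_0>T)\ge\frac12e^{-C_AT^2}$. ∎

## 3 Proof of Theorem 1.2

### 3.1 The order of magnitude

The bounds on $\mathbf EX_0$ follow from Theorem 1.1. Put $h(\lambda)=\frac12\mathbf E(X_0+X_1)=\mathbf EX_0+O(1)$.

The derivative of $-N^{-1}\mathbb E\log Z_{[0,N]}$ in $\lambda$ is the mean of $N^{-1}\sum_tX_t$. It is non-increasing in $\lambda$ by convexity. By monotonicity in the interval and stationarity, it converges to $h(\lambda)$ as $N\to\infty$.

Superadditivity and Lemma 2.3 give $0\le f(\lambda)\le C\Theta/\ell\le C\sqrt\lambda$. Therefore

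$$
f(\lambda)=\int_0^\lambda h(s)\,ds,\qquad h\text{ non-increasing}.\tag{3.1}
$$

In particular $f(\lambda)\ge c\sqrt\lambda$.

### 3.2 The amplitude

We first reduce the problem to a bounded number of slabs. Put
$$
Y_n=\Theta^{-1}\log Z_{0,n}(0,0),\qquad S_n=\Theta^{-1}\log\sum_{x,y}Z_{0,n}(x,y).
$$
By Corollary 2.4, $-C\Sigma_{0,n}\le Y_n\le S_n\le C\Sigma_{0,n}$.

**Lemma 3.1.** *For $n\ge2$, both $\mathbb EY_n$ and $\mathbb ES_n$ are within $C$ of $-nf(\lambda)\ell/\Theta$.*

**Proof.** Super- and subadditivity give $\mathbb EY_n\le-nf\ell/\Theta\le\mathbb ES_n$. It remains to bound $\mathbb E(S_n-Y_n)$.

Fix a large constant $M$. For a path with free endpoints, let $i$ and $j$ be the first and last indices in $[1,n-1]$ with height at most $M$. By Corollary 2.4, the possible parts before $i$ weigh at most $e^{\Theta\zeta_i}Z_{0,i}(0,x_i)$, where
$$
\zeta_i=2C_1\Sigma_{0,i}+2C_1M^2-c_1M(i-1).
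$$
The parts after $j$ obey the symmetric bound, with a variable $\zeta_j'$. The paths with no such index weigh at most $e^{\Theta\zeta_n}Z_{0,n}(0,0)$. Since $t\mapsto t^{1/\Theta}$ is subadditive,
$$
e^{S_n-Y_n}\le\Big(\sum_ie^{\zeta_i}\Big)\Big(\sum_je^{\zeta'_j}\Big)+e^{\zeta_n}.
$$
For large $M$, (2.2) gives $\mathbb Ee^{2\zeta_i}\le Ce^{-i}$, and likewise $\mathbb Ee^{2\zeta_j'}\le Ce^{-(n-j)}$. Now use the Cauchy–Schwarz and Jensen inequalities. ∎

Fix $n$ and let $J,A$ be large. Introduce the mesh times $t_k=2\lfloor k\ell/(2J)\rfloor$, $0\le k\le nJ$. We impose the wall and the field only at these times:

$$
F=\Theta^{-1}\log\sum_X\exp\Big\{\omega(X)-\lambda\sum_{k=1}^{nJ}(t_k-t_{k-1})X_{t_k}\Big\}.
$$

The sum is over paths from $(0,0)$ to $(n\ell,0)$ with $0\le X_{t_k}\le\nu AH$ for all $k$.

Choose $\delta\in\mathbb X\cap[1/n,2/n]$. Call a path *regular* if $|X|\le\nu AH$ throughout and $|X_t-X_{t_{k-1}}|\le\delta H$ on every $[t_{k-1},t_k]$.

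Cut an irregular path at the slab boundaries and at the one or two points that witness irregularity. Let $z$ be the largest absolute height of a cut point, and apply (2.1) to the pieces. The quadratic terms add up to at least $c_n\Theta\big(z^2+\min(J,A^2)\big)$. The error terms add up to at most $\Theta(3\Sigma_{0,n}+(n+2)\sqrt z)$. So, even without the field, the irregular paths weigh at most

$$
\exp\big\{\Theta\big(3\Sigma_{0,n}+C_n-c_n\min(J,A^2)\big)\big\}.
$$

Given $\eta>0$, take $J$ and $A$ large. Then, for all small $\lambda$, this is at most $\frac12e^{\Theta Y_n}$ with probability at least $1-\eta$.

For a regular path, the discretized and the true field terms differ by at most $C\Theta$. A regular path counted in $F$ stays above $-\delta H$. Lowering the wall to $-\delta H$ amounts to translating the environment and multiplying all weights by $e^{\lambda n\ell\delta H}\le e^{C\Theta}$. Hence, with probability at least $1-\eta$,

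$$
Y_n-C\le F\le S'_n+C,\tag{3.2}
$$

where $S'_n$ has the law of $S_n$ and $C$ does not depend on $n$.

The number of possible mesh configurations is polynomial in $\ell$, and different mesh intervals are independent. By (H3) and the choice of $\Theta$, the variable $F/\chi$ converges in law to

$$
F_{n,J,A}=\max\sum_{k=1}^{nJ}\Big[J^{-1/3}\mathcal S_k\big(J^{2/3}y_{k-1},J^{2/3}y_k\big)-\frac{y_k}J\Big].
$$

Here the $\mathcal S_k$ are independent Airy sheets, and the maximum is over $y_k\in[0,A]$ with $y_0=y_{nJ}=0$.

Let $\phi_B$ denote truncation to $[-B,B]$. The variables $Y_n,S_n$ are uniformly integrable in $\lambda$. So for $B\ge B(n)$, truncating $Y_n/\chi$ and $S_n/\chi$ changes their means by at most $1$. Apply (3.2) with $\eta=1/B$ and use Lemma 3.1. For all $J,A$ large depending on $n$ and $B$, we obtain

$$
\limsup_{\lambda\to0}\Big|\frac{f(\lambda)\ell}{\chi\Theta}+\frac1n\mathbb E\phi_B(F_{n,J,A})\Big|\le\frac Cn.\tag{3.3}
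$$

Since $n$ is arbitrary, $f\ell/(\chi\Theta)$ has a limit $\kappa$, which is positive and finite by Section 3.1. For two environments, the parameters $n,B,J,A$ can be chosen to suit both, so their limits coincide.

Finally $\chi\Theta/\ell\sim\sqrt{\chi\nu\lambda}$, which gives the asymptotics of $f$. By (3.1), $h(\lambda)$ lies between the difference quotients of $f$ on $[\lambda,(1+\varepsilon)\lambda]$ and on $[(1-\varepsilon)\lambda,\lambda]$. Letting $\lambda\to0$ and then $\varepsilon\to0$ gives the asymptotics of $\mathbf EX_0$. ∎

## 4 Loss of memory

### 4.1 Funnels

Let $Z^{(1)}=e^{\Theta S_1}$ be the total weight of the non-negative paths in slab $0$, with free endpoints. Let $Z^{(2)}$ be the sum of the products of weights over ordered pairs of such paths that do not meet. Put $S^{(2)}=\Theta^{-1}\log Z^{(2)}$.

**Lemma 4.1.** *For $0<s\le1$, one has $\ \mathbb E\big[(Z^{(2)})^s\big]\le\big(\mathbb E\big[(Z^{(1)})^s\big]\big)^2$.*

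**Proof.** By monotone convergence we may restrict to finitely many sites. Site by site, replace the factor $W=e^{\omega_v}$ seen by the second path with an independent copy $W'$.

No pair uses $v$ twice. So this step changes the sum from $a+(b+b')W$ to $a+bW+b'W'$, where $a,b,b'\ge0$ are independent of $W,W'$. The new sum is a convex combination of $a+(b+b')W$ and $a+(b+b')W'$. By concavity, the $s$-th moment does not decrease.

At the end the two paths see independent environments, and we drop the condition that they do not meet. ∎

The next lemma says that, with positive probability, sharing a route is far better than using two disjoint ones.

**Lemma 4.2.** *There is a constant $A_2$ such that, for every large $u_0$, there are $u_1$ and $p_*>0$ with the following property. For each small $\lambda$ there is $u\in[u_0,u_1]$ such that, with probability at least $p_*$, some $x_*,y_*\in\mathbb X\cap[0,A_2u]$ satisfy*

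$$
2K_0(x_*,y_*)\ge S^{(2)}+\tfrac12u^{7/4}.\tag{4.1}
$$

A slab with this property is called a *funnel*.

**Proof.** For an integer $j\ge0$, let $e^{\Theta R_j}$ be the total weight, without wall or field, of the paths in slab $0$ that start in $[j,j+1)$. The $R_j$ are identically distributed, and (2.1) gives
$$
|R_j|\le\Xi_0+\sqrt{j+1}+1.
$$

*Choice of $u$.* Put $b(u)=\log\mathbb Ee^{uR_0}$. For each fixed large $u$ and all small $\lambda$, (H2) and (2.2) give $cu^3\le b(u)\le Cu^3$. Hence there is $u_1$ such that, for every small $\lambda$, some power of two $u\in[u_0,u_1]$ satisfies

$$
b(2u)\ge2b(u)+2u^{11/4}.\tag{4.2}
$$

Otherwise, iterating the opposite inequality would give $b(u)\le C(u_0)u^{11/4}$ for powers of two up to $u_1$. This contradicts the cubic lower bound if $u_1$ is large.

*Disjoint pairs.* By Corollary 2.4(a),
$$
Z^{(1)}\le\sum_{j<u^3}e^{\Theta R_j}+e^{\Theta(C_1\Xi_0-c_1u^3)}.
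$$
Raise this to the power $s=u/\Theta$. Subadditivity and (2.2) give $\mathbb E[(Z^{(1)})^s]\le2u^3e^{b(u)}$. By Lemma 4.1,

$$
\mathbb Ee^{uS^{(2)}}\le4u^6e^{2b(u)}.\tag{4.3}
$$

*A favourable event.* Let $A\ge1$ and $A'$ be constants, fixed below independently of $u_0$. Put $j=\lceil A'u\rceil$ and
$$
\mathcal G=\big\{\Xi_0\le Au^2,\ \ 2R_j\ge S^{(2)}+u^{7/4}\big\}.
$$
We split the expectation $\mathbb Ee^{2uR_j}=e^{b(2u)}\ge1$.

- On $\{\Xi_0>Au^2\}$ we have $R_j\le2\Xi_0$. This event contributes at most $e^{-Au^3}\mathbb Ee^{5u\Xi_0}$, which is at most $1/4$ if $A$ is large.
- By (4.2) and (4.3), the event $\{2R_j<S^{(2)}+u^{7/4}\}$ contributes at most $4u^6e^{-u^{11/4}}e^{b(2u)}\le\frac14e^{b(2u)}$.

So $\mathcal G$ contributes at least $1/2$. On $\mathcal G$ we have $|R_j|+1\le2Au^2$. Hence $\mathbb P(\mathcal G)\ge p_*:=\frac12e^{-4Au_1^3}$.

*The event $\mathcal G$ implies (4.1).* Choose $x_*\in[j,j+1)$ and $y_*$ such that the free paths from $x_*$ to $y_*$ weigh at least $e^{\Theta(R_j-1)}$. By (2.1), $c_0(x_*-y_*)^2\le4Au^2$. Apply Lemma 2.2 with $D=2Au^2$, and take
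$$
A'=A_0\big(2\sqrt{A/c_0}+\sqrt{2A}\big).
$$
Half of this weight then comes from paths that stay in $[0,2j+1]$. These paths respect the wall, and the field costs them at most $Cu\Theta$. Thus $K_0(x_*,y_*)\ge R_j-Cu$. This gives (4.1) with $A_2=3A'$, provided $u_0$ is large. ∎

The gain in (4.1) has order $u^{7/4}$. We now show that reaching the entrance of a funnel costs only $O(u^{3/2})$.

**Lemma 4.3.** *There are constants $M_0,C_3$, and for each $M\ge M_0$ an integer $r$, with the following property. Let $M_0\le M_*\le M$ and let $\lambda$ be small. With probability at least $3/4$, for all $a\le M$ and $x_*\le M_*$ in $\mathbb X$,*

$$
\sum_xZ_{-r,0}(a,x)\le e^{C_3\Theta M_*^{3/2}}Z_{-r,0}(a,x_*).\tag{4.4}
$$

*The same holds with the direction of time reversed.*

**Proof.** By the maximal ergodic inequality, with probability at least $3/4$ we have $\Sigma_{i,0}\le A_1|i|$ for all $-r\le i<0$. Choose $M_0\ge1$ with $c_1M_0\ge2C_1A_1+1$, and put $n=\lceil\sqrt{M_*}\rceil$.

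Let $i\le-n$ be the last index with $x_i\le M_*$. The part of the path after $i$ has action at least $M_*(|i|-n)$. By Corollary 2.4, the possible such parts weigh at most
$$
\exp\big\{\Theta\big(CM_*^{3/2}-|i|\big)\big\}\,Z_{i,0}(x_i,x_*).
$$
Sum this over $x_i$ and $i$. By the same corollary, the paths with no such index weigh at most $e^{\Theta(CM^2-r)}Z_{-r,0}(a,x_*)$. It suffices to take $r\ge CM^2$. ∎

### 4.2 Coupling

**Lemma 4.4.** *Let each of $Q,Q'$ be either $\mu$ or a measure $P_{[s,t]}$ with $[s,t]\supset[0,n\ell]$, in the same environment. Then*
$$
\mathbb E\,Q\otimes Q'\big(X\text{ and }X'\text{ do not meet in }[0,n\ell]\big)\le Ce^{-cn}.
$$

**Proof.** Choose $u_0$ so large that, for all $u\ge u_0$,
$$
A_2u\ge M_0,\qquad4C_3(A_2u)^{3/2}+1\le\tfrac12u^{7/4}.
$$
Take $u_1,p_*,u$ from Lemma 4.2. Put $M_*=A_2u$ and $M=\max(A_2u_1,\,64C_2/p_*)$. Take $r$ from Lemma 4.3, and let $L=2r+1$.

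A *block* consists of $L$ consecutive slabs. It is *good* if its central slab is a funnel and both flanks satisfy Lemma 4.3. By independence, a block is good with probability at least $p_*/2$.

Consider a good block, and condition on the four endpoint heights of $X,X'$, supposed to be at most $M$. The probability that the paths avoid each other in the central slab is a ratio of partition functions. In the numerator, bound each of the four flanks by (4.4). In the denominator, keep only the paths through $x_*$ and $y_*$. The ratio is then at most

$$
\exp\Big\{\Theta\big(4C_3M_*^{3/2}+S^{(2)}-2K_0(x_*,y_*)\big)\Big\}\le e^{-\Theta}\le\tfrac12.\tag{4.5}
$$

We may assume $n=(J+1)L$ with $J\ge1$. For each offset $o\in\{0,\dots,L-1\}$, consider the $J$ consecutive blocks that start at slab $o$. With probability at least $1-Le^{-cJ}$, every offset has at least $p_*J/4$ good blocks.

Both $Q$ and $Q'$ are dominated by $\mu$, so Lemma 2.5 applies to them. Outside an event of averaged probability $Ce^{-n}$, at most $2C_2n/M\le4C_2JL/M$ indices $m\in[0,n]$ have $\max(x_m,x'_m)>M$. For some offset, these indices affect the endpoints of at most $8C_2J/M\le p_*J/8$ blocks. That offset has at least $p_*J/8$ good blocks whose endpoint heights are all at most $M$.

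For a fixed offset, the blocks are conditionally independent given their endpoint heights. By (4.5) and a union bound over offsets, the remaining probability of not meeting is at most $L2^{-p_*J/8}$. ∎

### 4.3 Relaxation to equilibrium

Let $X\sim P_{[-N,N]}$ and $X'\sim\mu$ be independent given $\omega$. By Lemma 4.4, they meet both in $[-N,-N/2]$ and in $[N/2,N]$, except on an event of averaged probability at most $Ce^{-cN/\ell}$.

When they do, exchange the two paths between their first and last meeting times in $[-N,N]$. This involution preserves the product measure and interchanges the restrictions to $[-N/2,N/2]$. So the total variation distance is at most the probability of the exceptional event. This proves Theorem 1.4. ∎

### 4.4 The correlation length

By Theorem 1.1, all moments of $X_0/H$ are bounded uniformly in $\lambda$.

For the upper bound in Theorem 1.3 we may assume $t\ge4$. Let $N$ be the largest even integer not exceeding $t/2$. Given $\omega$, sample $Y$ independently from $P_{[-N,N]}$ and $P_{[t-N,t+N]}$ on these two intervals. The intervals use disjoint sets of weights, so $Y_0$ and $Y_t$ are independent under the averaged law.

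By monotonicity we can couple $Y$ with $X\sim\mu$ so that $Y\le X$. Theorem 1.4 and Cauchy–Schwarz give $\mathbf E(X_0-Y_0)\le CHe^{-cN/\ell}$. Hence
$$
\mathbf E(X_0-Y_0)^2\le\big(\mathbf E(X_0-Y_0)\big)^{1/2}\big(\mathbf EX_0^3\big)^{1/2}\le CH^2e^{-cN/\ell},
$$
and the same holds at time $t$. The upper bound now follows from
$$
\mathbf{Cov}(X_0,X_t)=\mathbf{Cov}(X_0-Y_0,X_t)+\mathbf{Cov}(Y_0,X_t-Y_t).
$$

For the lower bound, fix $T$ so large that $\mathbf P(X_0>TH/2)\le1/2$. Theorem 1.1 also bounds $\mathbf P(X_0>TH)$ from below, so $\mathbf{Cov}(X_0,X_0)\ge cH^2$.

Let $0<t\le\varepsilon\ell$, $\varepsilon<1$ and $\delta>0$. Cut the path at time $t$, and use (2.1) and Lemma 2.3 to get
$$
\mu\big(|X_t-X_0|\ge\delta H\,\big|\,x_0,x_1\big)\le\exp\big\{\Theta\big(C\Xi_0+C\alpha(x_0,x_1)-c_0\delta^2/\varepsilon\big)\big\}.
$$
The variables $\Xi_0,x_0,x_1$ are tight uniformly in $\lambda$. Together with the moment bounds, this shows that $H^{-2}\mathbf E(X_t-X_0)^2\to0$ as $\varepsilon\to0$, uniformly in $\lambda$ and $t$. For even $t$, stationarity gives
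$$
\mathbf{Cov}(X_0,X_t)=\mathbf{Cov}(X_0,X_0)-\tfrac12\mathbf E(X_t-X_0)^2.
$$
This completes the proof of Theorem 1.3. ∎

## Appendix A. Uniform bounds on the free partition function

We prove Lemma 2.1 for slab $0$. Heights are in lattice units, and a pair has time gap $n$ and displacement $d$.

*One pair.* There are $c',C'>0$ such that, for every admissible pair and $u\ge0$,

$$
\mathbb P\Big(G(p,q)\notin\Big[-C'\frac{d^2}n-u,\ -c'\frac{d^2}n+u\Big]\Big)\le Ce^{-c\min(u^{3/2}n^{-1/2},\,u)}.\tag{A.1}
$$

For $|d|\le n/2$ this is (H1). For $|d|>n/2$, the lower bound follows from Chernoff's inequality along one fixed path. For the upper bound, put $q'=q+(2n,0)$ and apply (H1) to both terms in $G(p,q)\le G(p,q')-G(q,q')$.

*A family of pairs.* Fix $D\ge1$ and put $\psi=\min(D^{3/2},D\Theta^{1/4})$. Call an admissible pair with $p=(s,x)$ and $n\le2\ell$ *typical* if
$$
-2C'\frac{d^2}n-\Delta'\le G(p,q)\le-\frac{c'd^2}{2n}+\Delta',\qquad\Delta'=\big(D+(|x|/H)^{1/4}\big)\rho(n).
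$$
By (A.1), a pair fails to be typical with probability at most

$$
C\exp\Big\{-c\Big[\psi+(\ell/n)^{1/12}+(|x|/H)^{1/4}+d^2n^{-4/3}\Big]\Big\}.\tag{A.2}
$$

Let $\Gamma_k=8^k\mathbb Z\times4^k\mathbb Z$. Among the admissible pairs with times in $[-\ell,2\ell]$ and $n\le2\ell$, consider those for which one of the following holds:

1. $n\le\sqrt\ell$;
2. $n>\sqrt\ell$ and $|d|\ge n^{3/4}$;
3. both points lie in $\Gamma_k$ and $n\le100\cdot8^k$, for some $k\ge1$ with $8^k\le\ell$.

The third term in (A.2) allows us to sum over horizontal strips of height $H$. In the first two families, the bracket exceeds $\psi+\ell^{1/24}$, and each strip has polynomially many pairs. In the third family, each strip has at most $C(\ell/8^k)^{5/3}$ starting points at level $k$. There the last term allows summation over $d$, and the second term allows summation over $k$.

Thus all these pairs are typical with probability at least $1-Ce^{-c\psi}$. We work on this event.

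*Chaining.* Let $p=(s,x)$ and $q=(t,y)$ lie in slab $0$, with $n>\sqrt\ell$ and $|d|<n^{3/4}$. Define $k_0\le k_1$ by
$$
8^{k_0+1}\le\sqrt\ell<8^{k_0+2},\qquad8^{k_1+1}\le n<8^{k_1+2}.
$$
For $k_0\le k\le k_1$, choose $p_k^\pm\in\Gamma_k$ whose height is within $4^k$ of $x$ and whose time $s_k^\pm$ satisfies $8^k<\pm(s_k^\pm-s)\le2\cdot8^k$. Define $q_k^\pm$ in the same way.

The link between $p$ and $p^\pm_{k_0}$ belongs to the first family. The link between $p^\pm_k$ and $p^\pm_{k+1}$ belongs to the third, with gap between $6\cdot8^k$ and $15\cdot8^k$ and displacement at most $5\cdot4^k$.

Write $p^\pm,q^\pm$ for the points of level $k_1$, and put $D'=D+(\max(|x|,|y|)/H)^{1/4}$. Superadditivity and a geometric sum show that
$$
G(p,p^+),\ G(p^-,p),\ G(q^-,q),\ G(q,q^+)\ \ge-CD'\rho(n).
$$
Superadditivity also gives
$$
G(p,p^+)+G(p^+,q^-)+G(q^-,q)\le G(p,q)\le G(p^-,q^+)-G(p^-,p)-G(q,q^+).
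$$
The pairs $(p^+,q^-)$ and $(p^-,q^+)$ belong to the third family. Their gaps lie in $[n/2,3n/2]$, and their displacements are $d+O(n^{2/3})$. Consequently
$$
-Cd^2/n-CD'\rho(n)\le G(p,q)\le-cd^2/n+CD'\rho(n).
$$
This bound also holds for the first two families, hence for every admissible pair in the slab.

Finally, use $\max(|x|,|y|)\le\min(|x|,|y|)+|d|$, the inequality $Cz^{1/4}\le\sqrt z+C''$, and
$$
(|d|/H)^{1/4}\rho(n)\le\big(|d|n^{-2/3}\big)^{1/4}n^{1/3}\le\varepsilon d^2/n+C_\varepsilon\rho(n).
$$
For small $\varepsilon$ these give (2.1) with $\Xi_0\le CD$. ∎

## Appendix B. Avoiding the wall

We prove the lower bound in Lemma 2.3 for $i=0$, with $x,y\in\mathbb X$ and $|x-y|\le\Theta$. The idea is to climb quickly to a height at which the wall is not felt.

Put $A=8A_0$, $\eta=1/(4A_0)$ and $D=D_0(\Xi_0+\alpha(x,y))$. Choose the constant $D_0\ge1$ so large that
$$
\Xi_0+\big(\max(x,y)+A\sqrt D\big)^{1/2}\le D.
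$$
Let $w$ be as in Lemma 2.2, so that $w(\ell)=\sqrt D\,H$. The function $\varphi(t)=\min(t,Aw(t))$ is concave, increasing and $1$-Lipschitz.

Let $\bar\varphi(t)$ be the largest integer that does not exceed $\varphi(t)$ and has the parity of $t$. Then $\bar\varphi$ is a path. Since $|x-y|H\le\varphi(\ell)$, the paths $xH+\bar\varphi(t)$ and $yH+\bar\varphi(\ell-t)$ meet at some time $\tau\in[0,\ell]$. We follow the first up to $\tau$ and the second afterwards. By symmetry it suffices to treat the first part.

Let $t_0$ be the largest integer with $t_0\le Aw(t_0)$; note that $t_0\ge\lfloor\ell^{1/9}\rfloor$. Up to the time $t=\min(t_0,\tau)$ we use the straight ascending path. Since $t\le A^2D\rho(t)$, its weight without the field is at least $e^{-CD\Theta}$, by (2.1).

If $\tau>t_0$, put $t_{k+1}=\min(\lfloor(1+\eta)t_k\rfloor,\tau)$ and require the path to have height $xH+\bar\varphi(t_k)$ at each $t_k$. On $[t_k,t_{k+1}]$, an interval of length $n\le\eta t_k$, concavity bounds the displacement $d$ by
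$$
|d|\le n\varphi(t_k)/t_k+2\le\eta\varphi(t_k)+2.
$$
Also $w(n)\le w(t_k)\le2\varphi(t_k)/A$. Hence, for small $\lambda$,
$$
A_0\big(|d|+w(n)\big)\le\tfrac12\varphi(t_k)+2A_0\le\bar\varphi(t_k).
$$
By Lemma 2.2, half of the weight of this piece comes from paths with heights in $[0,2(x+A\sqrt D)H]$.

Moreover $d^2/n\le CD\rho(t_k)$, so by (2.1) these paths weigh at least $e^{-CD\rho(t_k)}$. The $t_k$ grow geometrically, and therefore $\sum_k\rho(t_k)\le C\Theta$.

All the paths constructed in this way are non-negative. The field costs each of them at most $C\Theta(x+y+\sqrt D)\le CD\Theta$. Thus $K_0(x,y)\ge-CD$. ∎
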